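\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\avg}{\operatorname{avg}}

\title[Sharp rigidity of commuting circle diffeomorphisms]{Sharp rigidity of commuting circle diffeomorphisms at finite smoothness}
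\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that commuting $C^r$ circle diffeomorphisms whose rotation numbers are simultaneously Diophantine with exponent $\sigma<r-1$ are simultaneously $C^{r-\sigma}$ conjugate to rotations, in the Zygmund sense when $r-\sigma$ is an integer. The result is global and holds for any number of generators. The loss of $\sigma$ derivatives characterizes the Diophantine class, and for vectors of exact exponent $\sigma$ the conclusion of $C^1$ conjugacy fails at $r=1+\sigma$. This answers a question of Fayad and Khanin. For almost every rotation vector, $C^r$ commuting pairs are $C^1$ rigid if and only if $r>3/2$. It follows that the Brun renormalizations introduced by Petkovi\'c converge exponentially for every simultaneously Diophantine vector and every base point, provided $r>1+\sigma$.
\end{abstract}

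\maketitle

\section{Introduction}\label{sec:intro}

The smoothness of the conjugacy between a circle diffeomorphism and a rotation is decided by a balance between the smoothness of the map and the arithmetic of its rotation number. For $\alpha\in\R^d$ put $\|q\alpha\|=\max_i\operatorname{dist}(q\alpha_i,\Z)$, and write $\alpha\in\DC(\sigma)$ if there is $c_0\in(0,1]$ such that
\[
\|q\alpha\|\ \ge\ c_0\,q^{-\sigma}\qquad\text{for all integers } q\ge1 .
\]
Dirichlet's theorem forces $\sigma\ge1/d$. For a single map the global theory was founded by Herman \cite{Herman} and Yoccoz \cite{Yoccoz}. Katznelson and Ornstein \cite{KO} proved that a $C^r$ diffeomorphism with rotation number in $\DC(\sigma)$ and $r>1+\sigma$ has a conjugacy of class $C^{r-\sigma-\epsilon}$ for every $\epsilon>0$. The $\epsilon$ was removed by Khanin and Teplinsky \cite{KT} for $r\le3$ and $r-\sigma<2$, and by Teplinsky \cite{Teplinsky} in part of the range $3<r<4$.

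For several commuting maps the problem was posed by Moser \cite{Moser}, who solved it for smooth maps close to rotations and showed that it does not reduce to the case of one map. Finer results close to rotations are in \cite[\S3]{Kra}. Fayad and Khanin \cite{FK} proved the global theorem in class $C^\infty$. At the end of \cite[\S3]{FK} they raise the problem of finding the optimal smoothness that guarantees a $C^1$ conjugacy under a given simultaneous Diophantine condition. On the topological side, Deroin, Kleptsyn and Navas \cite{DKN} showed that Denjoy's theorem holds for free actions of $\Z^d$ of class $C^{1+1/d+\epsilon}$.

The starting point of this paper is the recent work of Petkovi\'c \cite{Petkovic}, who renormalizes a commuting pair along the accelerated Brun algorithm. For pairs of class $C^r$ with $r>2$ he obtains exponential convergence of the renormalizations and a $C^{1+\gamma}$ conjugacy, with some $\gamma>0$, when the Brun expansion is of simultaneously bounded type and summably convergent. For a larger class of vectors, of full measure, he obtains a $C^1$ conjugacy. We shall see that all these vectors belong to $\DC(1)$.

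Here we treat every exponent and every number of generators, and we determine both the smoothness that is needed and the smoothness that is obtained.

\subsection*{Main results}
A $C^r$ action with rotation vector $\alpha\in\R^d$, $d\ge1$, is a family $f_1,\dots,f_d$ of commuting orientation preserving $C^r$ diffeomorphisms of $\T=\R/\Z$ with rotation numbers $\alpha_1,\dots,\alpha_d$. No rational independence is assumed. For $s>0$ let $\Lambda^s$ be the H\"older--Zygmund class. It equals $C^s$ when $s$ is not an integer. When $s$ is an integer it consists of the $C^{s-1}$ functions whose last derivative satisfies the Zygmund condition. For $s>1$ the action is $\Lambda^s$ linearizable if there is an orientation preserving diffeomorphism $h$, with $h$ and $h^{-1}$ of class $\Lambda^s$, such that $hf_ih^{-1}=R_{\alpha_i}$ for all $i$.

\begin{theoremA}
Let $\alpha\in\DC(\sigma)$ and $r>1+\sigma$. Then every $C^r$ action with rotation vector $\alpha$ is $\Lambda^{r-\sigma}$ linearizable.
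\end{theoremA}

Theorem A contains the linearization theorems of \cite{KO,KT,Teplinsky,FK,Petkovic} quoted above, and its proof uses none of them. As far as we know, the exact exponent in the whole range is new for $d=1$ as well. The next two theorems show that neither the exponent nor the threshold can be improved.

\begin{theoremB}
Let $\alpha\in\R^d\setminus\Q^d$ and $r>s>1$. All $C^r$ actions with rotation vector $\alpha$ are $\Lambda^s$ linearizable if and only if $\alpha\in\DC(r-s)$.
\end{theoremB}

\begin{theoremC}
Let $\alpha\in\R^d\setminus\Q^d$ and $r>1$, and suppose that $\liminf_{q\to\infty}q^{r-1}\|q\alpha\|<\infty$. Then there is a $C^r$ action with rotation vector $\alpha$ which is topologically conjugate, but not bi-Lipschitz conjugate, to the action by rotations.
\end{theoremC}

Thus if $0<\liminf q^\sigma\|q\alpha\|<\infty$, then all $C^r$ actions with rotation vector $\alpha$ are $C^1$ linearizable exactly when $r>1+\sigma$. For a single $C^2$ map of constant type, the failure of $C^1$ conjugacy is due to Herman, following an idea of Meyer. See Li and Wang \cite{LiWang} for the history and for stronger examples in that case. For given $r$, the only vectors outside $\Q^d$ for which Theorems A and C do not decide $C^1$ rigidity are those with $q^{r-1}\|q\alpha\|\to\infty$ that lie in no $\DC(\sigma)$ with $\sigma<r-1$.

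Almost every vector lies in $\DC(\sigma)$ for all $\sigma>1/d$, and every vector satisfies $\liminf q^{1/d}\|q\alpha\|\le1$. So Theorems A and C give the following.

\begin{theoremD}
For Lebesgue almost every $\alpha\in\R^d$, all $C^r$ actions with rotation vector $\alpha$ are $C^1$ linearizable if and only if $r>1+1/d$. In that case the conjugacy is of class $C^s$ for every $s<r-1/d$.
\end{theoremD}

For almost every vector a $C^3$ pair therefore has a $C^{5/2-\epsilon}$ conjugacy, where \cite{Petkovic} gives $C^1$ and the theory of a single map gives $C^{2-\epsilon}$. For a badly approximable vector, such as the Tribonacci vector, the conjugacy is $C^{5/2}$. Finally we return to the renormalization operator of \cite{Petkovic}, whose definition is recalled in Section \ref{sec:renorm}.

\begin{theoremE}
Let $\alpha\in\DC(\sigma)\subset\R^2$ with $1,\alpha_1,\alpha_2$ rationally independent, let $r>1+\sigma$, and let $\gamma\in(0,1)$ satisfy $\gamma\le r-1-\sigma$. For every $C^r$ pair with rotation vector $\alpha$, and uniformly in the base point, the branches of the $n$th renormalization differ from those of the rotation model by $O(2^{-\gamma n/3})$ in $C^1$. If moreover $\gamma\le r-2$, the same bound holds in $C^r$.

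Every vector with bounded Brun digits, and every vector which is fast renormalizable in the sense of \cite{Petkovic}, belongs to $\DC(1)$.
\end{theoremE}

Vectors of simultaneously bounded type have bounded digits. So the hypothesis of summable convergence can be deleted from Theorems A and B of \cite{Petkovic}, and the rate and the H\"older exponent there can be taken independent of the bounded type constant.

The proof of Theorem A uses no continued fraction algorithm. It has three main ingredients. An isoperimetric inequality on the circle produces words along which the images of an interval have small total length, and these words replace the dynamical partitions. An approximation by polynomials controls the distortion of words that are too long for cross ratio estimates. Once the conjugacy is $C^{1+\gamma}$, the $C^r$ norm of a group element grows at most linearly in its word length, and an averaging argument converts this into the exact exponent.

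\subsection*{Organization}
Section \ref{sec:group} sets up the group of lifts and gives a criterion for a $C^{1+\gamma}$ conjugacy. Section \ref{sec:low} verifies the criterion for $\sigma<1$. Section \ref{sec:scales} constructs efficient words at nonresonant scales, Section \ref{sec:bounds} proves the real bounds at these scales, and Section \ref{sec:rigidity} verifies the criterion for $\sigma\ge1$. Section \ref{sec:optimal} proves Theorem A. Section \ref{sec:renorm} proves Theorem E. Section \ref{sec:sharp} proves Theorems B and C.

\section{The group of lifts}\label{sec:group}

Until the end of Section \ref{sec:optimal} we fix $\alpha\in\DC(\sigma)$ and a $C^r$ action with rotation vector $\alpha$, where $r>1+\sigma$. Throughout we write $r=\ell+\theta$ with $\ell\ge1$ an integer and $0<\theta\le1$. Positive constants $C$ and $c$ may depend on the action and on the exponents that have been fixed, but never on a scale or on a group element.

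\begin{lemma}\label{lem:top}
There is an orientation preserving homeomorphism $h$ with $hf_ih^{-1}=R_{\alpha_i}$ for all $i$.
\end{lemma}

\begin{proof}
We first show that the action is minimal. If $r\ge2$ this is Denjoy's theorem, since some $\alpha_i$ is irrational. Let $r<2$, and number the generators so that $1,\alpha_1,\dots,\alpha_{d'}$ is a basis of the rational span of $1,\alpha_1,\dots,\alpha_d$. Dirichlet's theorem for $(\alpha_1,\dots,\alpha_{d'})$ gives $\sigma\ge1/d'$. Hence $r>1+1/d'$ and $d'\ge2$. The maps $f_1,\dots,f_{d'}$ generate a free action of $\Z^{d'}$, and by \cite[Th\'eor\`eme A]{DKN} a free action of $\Z^{d'}$ by $C^{1+1/d'+\epsilon}$ circle diffeomorphisms is minimal.

An abelian group of circle homeomorphisms preserves a probability measure. By minimality this measure has full support and no atoms, and its distribution function is the required $h$.
\end{proof}

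We use the same letter $h$ for a lift, and put $H=h^{-1}$. For $t\in\R$ let $g_t=H\circ R_t\circ H^{-1}$. Let
\[
\Gamma=\Z+\Z\alpha_1+\dots+\Z\alpha_d,\qquad L(t)=\min\{|k|_1\colon k\in\Z^d,\ t-k\cdot\alpha\in\Z\},\qquad \Gamma_N=\{t\in\Gamma\colon L(t)\le N\}.
\]
A word for $t\in\Gamma$ is a sequence $0=t_0,t_1,\dots,t_n$ with $t_j-t_{j-1}\in\{\pm\alpha_1,\dots,\pm\alpha_d\}$ and $t_n-t\in\Z$. Up to an integer translation it expresses $g_t$ as a composition of the letters $g_{\pm\alpha_i}$, which are lifts of the $f_i^{\pm1}$.

Intervals are closed unless stated otherwise. For an interval $J$ put
\[
m(J)=|H(J)|,\qquad M(\lambda)=\max_{|J|=\lambda}m(J).
\]
We call $M(\lambda)$ the mesh at scale $\lambda$. The set function $m$ is the lift of a probability measure on $\T$, so Fubini's theorem gives
\begin{equation}\label{eq:fubini}
\int_0^1m(J+x)\,dx\ =\ |J| .
\end{equation}
In particular $M(\lambda)\ge\lambda$. Also $M(W\lambda)\le2WM(\lambda)$ for $W\ge1$, and $M(\lambda)\to0$ as $\lambda\to0$.

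For $t\in\Gamma$ let $\psi_t=\log Dg_t\circ H$. The chain rule reads $\psi_{s+t}(x)=\psi_s(x+t)+\psi_t(x)$. The distortion of the elements of length at most $N$ at scale $\lambda$ is
\[
\Dist(N,\lambda)\ =\ \sup\big\{|\psi_t(x)-\psi_t(y)|\colon t\in\Gamma_N,\ |x-y|\le\lambda\big\}.
\]
We say that $\Gamma_N$ is $\lambda$ dense if it meets every interval of length $\lambda$. The following form of the Denjoy inequality rests on the commutation identity that is also used in \cite[\S7]{Petkovic}.

\begin{lemma}\label{lem:denjoy}
If $\Gamma_N$ is $\lambda$ dense, then $\|\psi_t\|_0\le2\Dist(N,\lambda)$ for all $t\in\Gamma_N$ with $|t|\le\lambda$.
\end{lemma}

\begin{proof}
Since $Dg_t$ has mean one, $\psi_t$ vanishes at some point $z$. Given $x$, choose $s\in\Gamma_N$ with $|x+s-z|\le\lambda$. Then $|\psi_t(x+s)|\le\Dist(N,\lambda)$. Moreover $\psi_t(x+s)-\psi_t(x)=\psi_s(x+t)-\psi_s(x)$, which is at most $\Dist(N,\lambda)$ in modulus.
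\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that there are $B\ge1$, $c>0$ and positive sequences $\lambda_n$, $N_n$ such that for all large $n$
\[
\lambda_n^B\le\lambda_{n+1}\le\lambda_n/2,\qquad \Gamma_{N_n}\text{ is }\lambda_{n+1}\text{ dense},\qquad \Dist(N_n,\lambda_n)\le C\lambda_n^c .
\]
Then $H$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.
\end{proposition}

\begin{proof}
Let $n$ be large and $\lambda_{n+1}<t\le\lambda_n$. Choose $s_n\in\Gamma_{N_n}\cap[t-\lambda_{n+1},t]$ and repeat with the remainder $t-s_n\in[0,\lambda_{n+1}]$. This gives $t=\sum_{j\ge n}s_j$ with $s_j\in\Gamma_{N_j}$ and $|s_j|\le\lambda_j$. By Lemma \ref{lem:denjoy}, $\|\psi_{s_j}\|_0\le C\lambda_j^c$. So the logarithms of the derivatives of $g_{s_n+\dots+s_j}$ converge uniformly. Hence $g_t$ is a $C^1$ diffeomorphism, and
\[
\|\log Dg_t\|_0\ \le\ C\lambda_n^c\ \le\ Ct^{c/B}.
\]
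By composition every $g_t$, $t\in\R$, is a $C^1$ diffeomorphism. The monotone function $H$ is differentiable at some point. Since $H(x+t)=g_t(H(x))$, it is differentiable everywhere, with $DH(x+t)=Dg_t(H(x))\,DH(x)$. As $H$ is not constant, $DH$ never vanishes, and the display shows that $\log DH$ is H\"older continuous.
\end{proof}

\section{Real bounds for exponents below one}\label{sec:low}

\subsection{Equidistribution}
This subsection applies to every $\sigma$. Fix a Schwartz function $\kappa\ge0$ on $\R^d$ with integral one, positive on $[-1,1]^d$, whose Fourier transform is supported in $(-1,1)^d$. A multiple of the square of the Fourier transform of an even bump function with small support will do. For $N\ge1$ put
\[
\pi_N(k)=N^{-d}\kappa(k/N),\qquad Q_N=(c_0N)^{1/\sigma}.
\]
If $1\le|q|\le Q_N$ then $\|q\alpha\|\ge1/N$. The Poisson summation formula therefore gives
\begin{equation}\label{eq:poisson}
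\sum_{k\in\Z^d}\pi_N(k)=1,\qquad \sum_{k\in\Z^d}\pi_N(k)\,e^{2\pi iq\,k\cdot\alpha}=0\quad\text{for } 1\le|q|\le Q_N .
\end{equation}
We also have $\sum_k\pi_N(k)|k|_1\le CN$. The next lemma is a form of the classical transference principle.

\begin{lemma}\label{lem:equi}
Let $J\subset\T$ be an arc of length $\lambda$.
\begin{enumerate}
\item[(i)] In any cube of $R^d$ points of $\Z^d$, the proportion of points $k$ with $k\cdot\alpha\in J$ is at most $C(\lambda+R^{-1/\sigma})$.
\item[(ii)] There is $k\in\Z^d$ with $k\cdot\alpha\in J$ and $|k|_1\le C\lambda^{-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Erd\H{o}s--Tur\'an inequality, a probability measure on $\T$ whose Fourier coefficients vanish for $1\le|q|\le Q$ gives $J$ the mass $\lambda+O(1/Q)$. Hence $\sum_{k\cdot\alpha\in J}\pi_N(k)=\lambda+O(N^{-1/\sigma})$. Taking $N=R$ and translating the cube gives (i).

The Fourier transform of $|x|^2\kappa(x)$ is also supported in $(-1,1)^d$, so the same argument gives $\sum_{k\cdot\alpha\in J}\pi_N(k)|k/N|^2\le C(\lambda+N^{-1/\sigma})$. If $N$ is a large constant multiple of $\lambda^{-\sigma}$, the first sum is at least $\lambda/2$ and the second is at most $C\lambda$. So some $k$ with $k\cdot\alpha\in J$ has $|k|\le CN$.
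\end{proof}

\subsection{The distortion estimate}
Below class $C^2$ one has to average over many words for the same element. This idea is due to Deroin, Kleptsyn and Navas \cite{DKN}. We implement it through the usual proof of Morrey's inequality.

\begin{lemma}\label{lem:morrey}
Let $\sigma<\tau\le\min(1,r-1)$ and $A\ge1$. Then $\Dist(A\lambda^{-\sigma},\lambda)\le C_AM(\lambda)^{\tau-\sigma}$ for $0<\lambda\le1$.
\end{lemma}

\begin{proof}
Fix $x,y$ in an interval $J$ of length $\lambda$, and put $M=M(\lambda)$ and $u(k)=\psi_{k\cdot\alpha}(x)-\psi_{k\cdot\alpha}(y)$. Since $\log Df_i$ is $\tau$ H\"older,
\[
|u(k+e_i)-u(k)|\ \le\ C\,m(J+k\cdot\alpha)^\tau .
\]
Let $\mathcal Q\subset\Z^d$ be a cube of side $R\le4A\lambda^{-\sigma}$. Integrating Lemma \ref{lem:equi}(i) against $m$ gives $\avg_{k\in\mathcal Q}m(J+k\cdot\alpha)\le C_AR^{-1/\sigma}$. Write $u_{\mathcal Q}$ for the mean of $u$ on $\mathcal Q$. Changing one coordinate at a time, and then using Jensen's inequality, we get
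\[
\avg_{\mathcal Q}|u-u_{\mathcal Q}|\ \le\ R\sum_i\avg_{k\in\mathcal Q}|u(k+e_i)-u(k)|\ \le\ C_AR\min\big(M^\tau,R^{-\tau/\sigma}\big).
\]
The same bound, multiplied by $2^d$, holds for $|u_{\mathcal Q'}-u_{\mathcal Q}|$ if $\mathcal Q'\subset\mathcal Q$ has side $R/2$. If $|k|_1\le A\lambda^{-\sigma}$, then $0$ and $k$ lie in such a cube whose side is a power of two. Summing along the dyadic subcubes that shrink to $0$ and to $k$ gives
\[
|u(k)|\ =\ |u(k)-u(0)|\ \le\ C_A\sum_{j\ge0}2^j\min\big(M^\tau,2^{-j\tau/\sigma}\big)\ \le\ C_AM^{\tau-\sigma}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:low}
If $\sigma<1$, then $H$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.
\end{proposition}

\begin{proof}
Let $\tau=\min(1,r-1)$, $\lambda_n=4^{-n}$ and $N_n=C\lambda_{n+1}^{-\sigma}$, so that $\Gamma_{N_n}$ is $\lambda_{n+1}$ dense by Lemma \ref{lem:equi}(ii). By Lemma \ref{lem:morrey}, $\Dist(N_n,\lambda_n)\le CM(\lambda_n)^{\tau-\sigma}$, which tends to zero. Pick $t\in\Gamma_{N_n}\cap[\lambda_{n+1},2\lambda_{n+1}]$. For large $n$, Lemma \ref{lem:denjoy} gives $Dg_t\ge1/2$. If $|J|=\lambda_{n+1}$, then $J$ and $J+t$ have disjoint interiors and lie in an interval of length $\lambda_n$. Hence $\frac32M(\lambda_{n+1})\le M(\lambda_n)$. So $M(\lambda_n)\le C\lambda_n^c$, and Proposition \ref{prop:criterion} applies.
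\end{proof}

\section{Nonresonant scales}\label{sec:scales}

In Sections \ref{sec:scales} to \ref{sec:rigidity} we assume $\sigma\ge1$. Then $r>2$ and $\ell\ge2$.

\begin{definition}
A number $\lambda\in(0,1/40]$ is a nonresonant scale if $\|q\alpha\|\ge\lambda$ for all $1\le q\le1/(2\lambda)$.
\end{definition}

\begin{lemma}\label{lem:exist}
For every $\lambda_0\in(0,1/40]$ there is a nonresonant scale in $[c_0\lambda_0^\sigma,\lambda_0]$.
\end{lemma}

\begin{proof}
Let $q$ minimize $\delta=\|q\alpha\|$ over $1\le q\le1/(2\lambda_0)$. If $\delta\ge\lambda_0$ then $\lambda_0$ is nonresonant. Otherwise $c_0\lambda_0^\sigma\le\delta<\lambda_0$, and we claim that $\delta$ is nonresonant. Suppose that $1\le q'\le1/(2\delta)$ and $\|q'\alpha\|<\delta$. Then $q'>q$ by minimality. Let $p,p'\in\Z^d$ be nearest to $q\alpha,q'\alpha$. We have $|qp'-q'p|_\infty\le q\delta+q'\delta<1$, so $p'/q'=p/q$. Thus $\|q'\alpha\|=(q'/q)\delta>\delta$, a contradiction.
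\end{proof}

\subsection{An isoperimetric inequality}

\begin{lemma}\label{lem:iso}
Let $\lambda$ be nonresonant. Let $E\subset\T$ be a nonempty proper subset such that all components of $E$ and of its complement have length at least $\lambda$. Then $|E\,\triangle\,(E+\alpha_i)|\ge\lambda/2$ for some $i$.
\end{lemma}

\begin{proof}
The set $E$ has $q\le1/(2\lambda)$ components. Choose $i$ with $\|q\alpha_i\|\ge\lambda$, put $E'=E+\alpha_i$, and suppose $|E\triangle E'|<\lambda/2$. Let $a$ be the left endpoint of a component of $E$. Then $E'$ omits a point of $(a-\lambda/2,a)$ and contains a point of $(a,a+\lambda/2)$. So a component of $E'$ has a left endpoint $a'$ with $|a'-a|<\lambda/2$. Since components and gaps have length at least $\lambda$, the open arc between $a$ and $a'$ lies in $E\triangle E'$. Left endpoints are $2\lambda$ separated, so these arcs are disjoint and $a\mapsto a'$ is a bijection between the two sets of left endpoints. Therefore $q\alpha_i\equiv\sum_a(a'-a)$ modulo one, and $\|q\alpha_i\|\le|E\triangle E'|<\lambda/2$, a contradiction.
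\end{proof}

\begin{lemma}\label{lem:transport}
Let $\lambda$ be nonresonant.
\begin{enumerate}
\item[(i)] Let $w$ be a positive continuous function on $\T$ and put $w^*(z)=\max_{[z-3\lambda,z+3\lambda]}w$. For every $y\in\T$ there is a word $t_0,\dots,t_n$ with
\[
\|t_n-y\|\le2\lambda,\qquad \sum_{j<n}w(t_j)\ \le\ \frac{4d}{\lambda}\int_\T w^* .
\]
\item[(ii)] The set $\Gamma_{4d/\lambda}$ is $4\lambda$ dense.
\item[(iii)] For every $N\ge1$ the image of $\Gamma_N$ in $\T$ contains a $\lambda$ separated set with at least $\frac1{24}\min(N,1/\lambda)$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\ge0$ let $V_s\subset\T$ be the set of endpoints of words with $\sum_{j<n}w(t_j)\le s$. It is finite and contains $0$. Let
\[
E_s\ =\ \big\{z\in\T\colon[z-\lambda,z+\lambda]\subset V_s+[-2\lambda,2\lambda]\big\}.
\]
The complement of $E_s$ is the union of the arcs $(a+\lambda,b-\lambda)$ over the gaps $(a,b)$ of $V_s$ that are longer than $4\lambda$. So Lemma \ref{lem:iso} applies to $E_s$ unless $E_s=\T$. Since $\Gamma$ is dense, $v(z)=\min\{s\ge0\colon z\in E_s\}$ is a bounded function.

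Appending a letter to the words that end within $3\lambda$ of $z$ shows that $z\in E_s$ implies $z\pm\alpha_i\in E_{s+w^*(z)}$. Hence $|v(z-\alpha_i)-v(z)|\le w^*(z)+w^*(z-\alpha_i)$, and
\[
\frac\lambda2\,\sup v\ \le\ \sum_i\int_0^\infty|E_s\,\triangle\,(E_s+\alpha_i)|\,ds\ =\ \sum_i\int_\T|v(z-\alpha_i)-v(z)|\,dz\ \le\ 2d\int_\T w^* .
\]
Every $y$ lies within $2\lambda$ of $V_{v(y)}$, which proves (i).

Now take $w=1$, so that $V_s$ is the image of $\Gamma_s$. Then (i) gives (ii). Moreover $E_{s+1}\supset E_s\cup(E_s+\alpha_i)$, so $|E_{s+1}|\ge|E_s|+\lambda/4$ unless $E_s=\T$. As $|E_0|\ge2\lambda$, we get $|E_N|\ge\min(1,N\lambda/4)$. The arcs of length $6\lambda$ centred at the points of a maximal $\lambda$ separated subset of $V_N$ cover $E_N$, which gives (iii).
\end{proof}

\subsection{Efficient words}
Averaging over the base point, as in \cite[\S7]{Petkovic}, bounds the total length of the images of a typical interval along a word. Lemma \ref{lem:transport} lets us move any interval to a typical position and back.

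\begin{proposition}\label{prop:words}
Let $\lambda$ be nonresonant and let $J$ be an interval with $|J|\ge\lambda$. Every $t\in\Gamma$ has a word $t_0,\dots,t_n$ with
\[
\sum_{j=0}^nm(J+t_j)\ \le\ C\,|J|\,\big(\lambda^{-1}+L(t)\big).
\]
\end{proposition}

\begin{proof}
Let $s_0,\dots,s_L$ be a word for $t$ with $L=L(t)$, and let $J'=J+[-2\lambda,2\lambda]$. By \eqref{eq:fubini} there is $y$ with $\sum_{j=0}^Lm(J'+y+s_j)\le5(L+1)|J|$. Put $w(z)=m(J+z)+m(J+t+z)$. By \eqref{eq:fubini} again, $\int w^*\le14|J|$. Lemma \ref{lem:transport}(i) gives a word $x_0,\dots,x_p$ with $\|x_p-y\|\le2\lambda$ and $\sum_{j<p}w(x_j)\le56d|J|/\lambda$. The word
\[
x_0,\ \dots,\ x_{p-1},\quad x_p+s_0,\ \dots,\ x_p+s_L,\quad x_{p-1}+s_L,\ \dots,\ x_0+s_L
\]
represents $t$. Its first and last parts together contribute $\sum_{j<p}w(x_j)$, and its middle part contributes at most $5(L+1)|J|$.
\end{proof}

\section{Real bounds at nonresonant scales}\label{sec:bounds}

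In this section $\lambda$ is a sufficiently small nonresonant scale, $M=M(\lambda)$ and $\beta=\min(1,r-2)$. The normalization of an increasing map on an interval is obtained by rescaling its domain and its range affinely onto $[-1,1]$.

\subsection{M\"obius approximation}
The first estimate is the analogue for actions of Yoccoz's improved Denjoy inequality \cite{Yoccoz}. As in \cite{KT}, we measure the distance from the M\"obius group by the distortion of cross ratios.

\begin{lemma}\label{lem:improved}
There is $a\in\Gamma\cap[4\lambda,8\lambda]$ with $\|\psi_a\|_0\le CM^{\beta/2}$.
\end{lemma}

\begin{proof}
Put $N=4d/\lambda$ and take $a\in\Gamma_N\cap[4\lambda,8\lambda]$, by Lemma \ref{lem:transport}(ii). The logarithms of the derivatives of the letters are Lipschitz, so Proposition \ref{prop:words} gives $\Dist(N,8\lambda)\le C$. By Lemma \ref{lem:denjoy}, $\|\psi_a\|_0\le C$. In particular the function $m_a(x)=m([x,x+a])$ takes comparable values at $x$ and $x+a$.

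For a diffeomorphism $g$ and $y\ne z$ put
\[
Sg(y,z)\ =\ \log\frac{g(z)-g(y)}{z-y}-\tfrac12\log Dg(y)-\tfrac12\log Dg(z).
\]
Then $S(g\circ g')(y,z)=Sg(g'y,g'z)+Sg'(y,z)$. For a letter $g$, the difference quotient differs from the arithmetic mean of $Dg(y)$ and $Dg(z)$ by $O(|z-y|^{1+\beta})$, and this mean differs from the geometric mean by $O(|z-y|^2)$. So $|Sg(y,z)|\le C|z-y|^{1+\beta}$. Summing along the word of Proposition \ref{prop:words} gives
\begin{equation}\label{eq:S}
|Sg_s(y,z)|\ \le\ CM^\beta\qquad\text{for } s\in\Gamma_N,\quad y,z\in H(J),\quad |J|\le5a .
\end{equation}

Let $v=(Dg_a)^{-1/2}$, which is bounded above and below. Take $y_1<y_2<y_3$ in such an interval $H(J)$. By \eqref{eq:S}, $g_a(y_j)-g_a(y_i)=e^{O(M^\beta)}(y_j-y_i)/(v(y_i)v(y_j))$. These increments are additive, and multiplying by $v(y_1)v(y_2)v(y_3)/(y_3-y_1)$ we obtain
\[
\frac{y_3-y_2}{y_3-y_1}\big(v(y_1)-v(y_2)\big)+\frac{y_2-y_1}{y_3-y_1}\big(v(y_3)-v(y_2)\big)\ =\ O(M^\beta).
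\]
Let $x_*$ maximize $|\psi_a|$ and put $\omega=\psi_a(x_*)$. Take $y_1=H(x_*-a)$, $y_2=H(x_*)$ and $y_3\le H(x_*+3a)$. Since $y_2$ is a global extremum of $v$, the two terms have the same sign. The coefficient of the second is bounded below. Hence
\begin{equation}\label{eq:const}
\psi_a\ =\ \omega+O(M^\beta)\qquad\text{on }[x_*,x_*+3a].
\end{equation}

Consider the cross ratio of the points $z_j=H(x+ja)$, $0\le j\le3$,
\[
X(x)\ =\ \frac{(z_2-z_0)(z_3-z_1)}{(z_1-z_0)(z_3-z_2)}\ =\ \Big(1+\frac{m_a(x+a)}{m_a(x)}\Big)\Big(1+\frac{m_a(x+a)}{m_a(x+2a)}\Big).
\]
For $s\in\Gamma_N$, \eqref{eq:S} gives
\[
\log\frac{X(x+s)}{X(x)}\ =\ Sg_s(z_0,z_2)+Sg_s(z_1,z_3)-Sg_s(z_0,z_1)-Sg_s(z_2,z_3)\ =\ O(M^\beta).
\]
Choose $x$ so that $x+a$ minimizes $m_a$. Then $X(x)\le4$. Choose $s\in\Gamma_N$ with $x+s\in[x_*,x_*+a]$. By \eqref{eq:const}, $X(x+s)=(1+e^\omega)(1+e^{-\omega})e^{O(M^\beta)}$. So $\cosh^2(\omega/2)\le e^{CM^\beta}$, and $|\omega|\le CM^{\beta/2}$.
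\end{proof}

\begin{lemma}\label{lem:flat}
Let $16\le W\le M^{-\beta/4}$. On every interval of length $W\lambda$, the normalization of $H$ is within $C/W$ of the identity in the $C^0$ norm.
\end{lemma}

\begin{proof}
Cover the interval, from its left endpoint, by consecutive intervals of length $a$. Their number is comparable to $W$. By Lemma \ref{lem:improved} their images under $H$ have equal lengths up to a factor $\exp(CWM^{\beta/2})=1+O(1/W)$. This gives the claim at the subdivision points, and monotonicity gives it everywhere.
\end{proof}

\subsection{Polynomial approximation}
Cross ratios make no use of smoothness beyond $C^3$. The next lemma uses all of it. Its point is that the sum of the distances of the factors from the identity may be an arbitrarily large power of $1/\eta$.

\begin{lemma}\label{lem:composition}
For every $B\ge1$ there are $\rho,\eta_0\in(0,1)$ with the following property. Let $0<\eta\le\eta_0$, let $\phi_1,\dots,\phi_n$ be increasing $C^1$ diffeomorphisms of $[-1,1]$, and let $P_1,\dots,P_n$ be real polynomials. Put $s_j=\max|P_j(z)-z|$, the maximum being over the complex unit disk, and $\epsilon_j=\|\phi_j-P_j\|_{C^1[-1,1]}$. Suppose that
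\begin{enumerate}
\item[(a)] $\|\phi_b\circ\dots\circ\phi_{a+1}-\id\|_0\le\eta$ for all $0\le a<b\le n$,
\item[(b)] $\max_js_j\le\eta$ and $\sum_js_j\le\eta^{-B}$,
\item[(c)] $\sum_j\epsilon_j\le\eta$.
\end{enumerate}
Then $|\log D(\phi_n\circ\dots\circ\phi_1)|\le\eta^{1/3}$ on $[-\rho,\rho]$.
\end{lemma}

\begin{proof}
For a block of indices $a<j\le b$ put $\Phi_{a,b}=\phi_b\circ\dots\circ\phi_{a+1}$ and $\Pi_{a,b}=P_b\circ\dots\circ P_{a+1}$, and call $\sum_{a<j\le b}s_j$ its weight. For $0<R\le1/2$ and $w\ge1/20$ consider the statement
\[
\mathcal P(w,R)\colon\qquad |\Pi_{a,b}(z)-z|\le R/10\quad\text{for } |z|\le R\text{ and all blocks of weight at most } w .
\]
The triangle inequality gives $\mathcal P(1/20,1/2)$.

\emph{Improving the bound.} Assume $\mathcal P(w,R)$, with $\eta$ small in terms of $R$. We claim that there is an absolute constant $c_1\in(0,1/2)$ such that every block of weight at most $w$ satisfies
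\begin{equation}\label{eq:improve}
|\Pi_{a,b}(z)-z|\le\eta^{1/2}\ \text{ for } |z|\le c_1R,\qquad |\log D\Phi_{a,b}-\log D\Pi_{a,b}|\le C\eta/R\ \text{ on }[-R/4,R/4].
\end{equation}
By Cauchy's estimates, the polynomial $\Pi$ of any subblock has $|D\Pi-1|\le1/5$ and $|D^2\Pi|\le1/R$ for $|z|\le R/2$. Let $x\in[-R/4,R/4]$, and put $x_j=\Phi_{a,j}(x)$ and $x_j'=P_j(x_{j-1})$. Then $|x_j-x_j'|\le\epsilon_j$, and both points lie in $[-R/2,R/2]$ by (a) and (c). The maps $\Psi_j=\Pi_{j,b}\circ\Phi_{a,j}$ interpolate between $\Psi_a=\Pi_{a,b}$ and $\Psi_b=\Phi_{a,b}$. They satisfy
\[
|\Psi_j(x)-\Psi_{j-1}(x)|=|\Pi_{j,b}(x_j)-\Pi_{j,b}(x_j')|\le2\epsilon_j,\qquad
\frac{D\Psi_j(x)}{D\Psi_{j-1}(x)}=\frac{D\Pi_{j,b}(x_j)}{D\Pi_{j,b}(x_j')}\,\frac{D\phi_j(x_{j-1})}{DP_j(x_{j-1})}=e^{O(\epsilon_j/R)} .
\]
Summing over $j$ gives the second part of \eqref{eq:improve}. With (a) it also gives $|\Pi_{a,b}-\id|\le3\eta$ on $[-R/4,R/4]$. In the disk of radius $R$ slit along this segment, the slit has harmonic measure at least $2/3$ from all points with $|z|\le c_1R$, for a suitable absolute $c_1$. Since $|\Pi_{a,b}-\id|\le1$ on the disk, the two constants theorem bounds $|\Pi_{a,b}(z)-z|$ at these points by $(3\eta)^{2/3}\le\eta^{1/2}$.

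\emph{Increasing the weight.} As $s_j\le w/2$, a block of weight at most $\eta^{-1/4}w$ can be cut into at most $3\eta^{-1/4}$ consecutive blocks of weight at most $w$. By \eqref{eq:improve} their successive compositions move a point of the disk of radius $c_1R/2$ by at most $3\eta^{1/4}$, which is less than $c_1R/20$ for small $\eta$. So $\mathcal P(w,R)$ implies $\mathcal P(\eta^{-1/4}w,c_1R/2)$.

After $\lceil4B\rceil+1$ steps we reach $\mathcal P(\eta^{-B},R)$ with $R$ depending only on $B$. By (b), \eqref{eq:improve} now applies to the whole composition. With $\rho=c_1R/2$, Cauchy's estimate gives $|\log D\Phi_{0,n}|\le C_B\eta^{1/2}\le\eta^{1/3}$ on $[-\rho,\rho]$.
\end{proof}

\begin{proposition}\label{prop:long}
For every $b\in(0,r-2)$ there is $c>0$ such that, at all sufficiently small nonresonant scales,
\[
\Dist\big(\lambda^{-1}M^{-b},\,4\lambda\big)\ \le\ M^c .
\]
\end{proposition}

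\begin{proof}
Fix $0<\epsilon\le\beta/4$ with $(r+1)\epsilon\le r-2-b$, and put $W=M^{-\epsilon}$. Let $L(t)\le\lambda^{-1}M^{-b}$, let $J_0$ be an interval of length $4\lambda$, and let $J$ be the concentric interval of length $W\lambda$. Take the word $t_0,\dots,t_n$ of Proposition \ref{prop:words} for $t$ and $J$, and put $m_j=m(J+t_j)$. Then
\[
m_j\le2WM,\qquad \sum_jm_j\le CWM^{-b},\qquad \sum_jm_j^{r-1}\le CW^{r-1}M^{r-2-b}\le CM^{2\epsilon}.
\]
Let $\phi_j$ be the normalization of the letter $g_{t_j-t_{j-1}}$ on $H(J+t_{j-1})$, and let $P_j$ be its Taylor polynomial of degree $\ell$ at $0$. We have $D^k\phi_j=O(m_{j-1}^{k-1})$ for $2\le k\le\ell$, the $\theta$ H\"older constant of $D^\ell\phi_j$ is $O(m_{j-1}^{r-1})$, and $\phi_j$ fixes $\pm1$. In the notation of Lemma \ref{lem:composition} this gives $s_j\le Cm_{j-1}$ and $\epsilon_j\le Cm_{j-1}^{r-1}$.

Let $\widehat H_j$ be the normalization of $H$ on $J+t_j$. Then $\phi_j\circ\dots\circ\phi_{i+1}=\widehat H_j\circ\widehat H_i^{-1}$. By Lemma \ref{lem:flat}, hypothesis (a) holds with $\eta=C_1M^\epsilon$ for some constant $C_1$. For small $M$, hypotheses (b) and (c) hold with $B=2r/\epsilon$ by the display above. Finally, by Lemma \ref{lem:flat}, the interval $H(J_0)$ lies within $C/W<\rho$ of $0$ in the normalized coordinate of $H(J)$. So the oscillation of $\psi_t$ on $J_0$ is at most $2\eta^{1/3}\le M^{\epsilon/4}$.
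\end{proof}

\section{Rigidity}\label{sec:rigidity}

We now deduce a recursion for the mesh. The way in which such a recursion drives $\log M(\lambda)/\log\lambda$ to one goes back to Yoccoz \cite[\S7]{Yoccoz} and is also used in \cite{FK}. What matters here is that $b$ can be any number below $r-2$.

\begin{lemma}\label{lem:mesh}
Let $b\in(0,r-2)$. If $\lambda'\le\lambda$ are sufficiently small nonresonant scales, then
\[
M(\lambda')\ \le\ C\,M(\lambda)\,\max\big(\lambda'/\lambda,\ M(\lambda)^b\big).
\]
\end{lemma}

\begin{proof}
Put $M=M(\lambda)$ and $N=\lambda^{-1}M^{-b}$. Apply Lemma \ref{lem:transport}(iii) at the scale $\lambda'$. By the pigeonhole principle some interval $[y,y+\lambda]$ contains a $\lambda'$ separated set $Z\subset\Gamma_N$ with
\[
\#Z\ \ge\ c\lambda\min(N,1/\lambda')\ =\ c\min\big(M^{-b},\lambda/\lambda'\big).
\]
Let $J'=[x,x+\lambda']$ and $J=[x+y,x+y+2\lambda]$. The intervals $J'+t$, $t\in Z$, have disjoint interiors and lie in $J$. By Proposition \ref{prop:long} the oscillation of $\psi_t$ on $J-t$ is at most one. Hence
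\[
\frac{m(J'+t)}{m(J)}\ \ge\ e^{-1}\frac{m(J')}{m(J-t)}\ \ge\ \frac{m(J')}{2eM}.
\]
Summing over $t\in Z$ gives $m(J')\le2eM/\#Z$.
\end{proof}

\begin{proposition}\label{prop:high}
If $\sigma\ge1$, then $H$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.
\end{proposition}

\begin{proof}
Since $r-1>\sigma$, we can choose $p_0>1$, $p_1$ and $b$ with $p_0\sigma<p_1<1+b<r-1$. By Lemma \ref{lem:exist} there is a sequence of small nonresonant scales with $\lambda_n^{p_1}\le\lambda_{n+1}\le\lambda_n^{p_0}$. Write $M(\lambda_n)=\lambda_n^{\rho_n}$, so that $0<\rho_n\le1$. Let $p=\log\lambda_{n+1}/\log\lambda_n\in[p_0,p_1]$. Taking logarithms in Lemma \ref{lem:mesh} gives
\[
\frac{\rho_{n+1}}{\rho_n}\ \ge\ \min\Big(1+\frac{p-1}{p}\cdot\frac{1-\rho_n}{\rho_n},\ \frac{1+b}{p}\Big)-\frac{C}{|\log M(\lambda_n)|}\ \ge\ 1+c(1-\rho_n)-o(1).
\]
Fix $\epsilon\in(0,1)$. For large $n$ this ratio is at least $1+c\epsilon/2$ when $\rho_n\le1-\epsilon$, and it is at least $1-\epsilon$ in any case. So $\rho_n$ eventually exceeds $1-\epsilon$, and from then on it stays above $(1-\epsilon)^2$. Therefore $\rho_n\to1$.

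Put $N_n=4d/\lambda_{n+1}$. Since $p_1<1+b$, we have $N_n\le\lambda_n^{-1}M(\lambda_n)^{-b}$ for large $n$. Proposition \ref{prop:long} gives $\Dist(N_n,4\lambda_n)\le\lambda_n^{c}$ for some $c>0$, and $\Gamma_{N_n}$ is $4\lambda_{n+1}$ dense by Lemma \ref{lem:transport}(ii). So Proposition \ref{prop:criterion} applies to the scales $4\lambda_n$.
\end{proof}

\section{The optimal regularity of the conjugacy}\label{sec:optimal}

Now $\sigma$ is arbitrary again. By Propositions \ref{prop:low} and \ref{prop:high}, $H$ is a $C^{1+\gamma}$ diffeomorphism, and we may assume $0<\gamma<\theta$.

For a periodic function $u$ and $a=k+\vartheta$, with $k\ge0$ an integer and $0<\vartheta\le1$, let $\|u\|_a$ be the sum of $\|u\|_0$ and of the $\vartheta$ H\"older constant of $D^ku$. We use two standard facts, see \cite[Appendix A]{Hormander}. The first is the convexity inequality
\begin{equation}\label{eq:convex}
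\|u\|_{(1-\nu)a+\nu a'}\ \le\ C\,\|u\|_a^{1-\nu}\|u\|_{a'}^\nu,\qquad0\le\nu\le1 .
\end{equation}
The second is that, for lifts $g$ of circle diffeomorphisms with a fixed bound on $\|\log Dg\|_0$,
\begin{equation}\label{eq:tame}
\|Dg\|_a\le C\big(1+\|\log Dg\|_a\big),\qquad \|D(g^{-1})\|_a\le C\|Dg\|_a .
\end{equation}
Let $E_Q(u)$ be the uniform distance from $u$ to the trigonometric polynomials of degree at most $Q$. By the theorems of Jackson, Bernstein and Zygmund \cite[Chapter III]{Zygmund}, $E_Q(u)\le CQ^{-a}\|u\|_a$, and $u\in\Lambda^s$ if and only if $E_Q(u)=O(Q^{-s})$.

\subsection{Linear growth of the norms}

\begin{proposition}\label{prop:linear}
For every $t\in\Gamma$ one has $\|Dg_t\|_{r-1}\le C(1+L(t))$.
\end{proposition}

\begin{proof}
Put $k=\ell-1$ and $\varphi_t=\log Dg_t$. The functions $\varphi_t$ are bounded in $C^\gamma$, uniformly in $t$. Define
\[
[t]\ =\ \sup_{y\ne z}\ \frac{|D^k\varphi_t(y)-D^k\varphi_t(z)|}{|h(y)-h(z)|^\theta\,Dh(y)^k}.
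\]
Then $1+[t]$ is comparable to $1+\|\varphi_t\|_{r-1}$. We claim that for some $c\in(0,1)$
\begin{equation}\label{eq:subadd}
[s+t]\ \le\ [s]+[t]+C\big(1+[s]+[t]\big)^{1-c}\qquad\text{for all } s,t\in\Gamma .
\end{equation}
We have $\varphi_{s+t}=\varphi_s\circ g_t+\varphi_t$. Since $h\circ g_t=h+t$ and $(Dh\circ g_t)Dg_t=Dh$,
\begin{equation}\label{eq:main}
\big|D^k\varphi_s(g_ty)-D^k\varphi_s(g_tz)\big|\,Dg_t(y)^k\ \le\ [s]\,|h(y)-h(z)|^\theta\,Dh(y)^k .
\end{equation}
For $k=0$ this proves the claim. For $k\ge1$, the derivative $D^k(\varphi_s\circ g_t)$ is a linear combination of terms
\[
(D^j\varphi_s\circ g_t)\,e^{j\varphi_t}\prod_iD^{j_i}\varphi_t,\qquad j\ge1,\quad j_i\ge1,\quad j+\sum_ij_i=k,
\]
and the term with $j=k$ has coefficient one. Expand the increment of each term between $y$ and $z$ by changing one factor at a time. One of the resulting expressions is the one in \eqref{eq:main}. Each of the others is at most $C|y-z|^\theta$ times a product of at least two norms $\|\varphi_s\|_{a_i}$ or $\|\varphi_t\|_{a_i}$, where $a_i\ge\theta>\gamma$ and $\sum_ia_i=r-1$. Interpolating between $\gamma$ and $r-1$ by \eqref{eq:convex}, such a product is at most $C(1+[s]+[t])^\nu$ with
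\[
\nu\ =\ \sum_i\frac{a_i-\gamma}{r-1-\gamma}\ \le\ \frac{r-1-2\gamma}{r-1-\gamma}\ <\ 1 .
\]
This proves \eqref{eq:subadd}.

Let $A_n=2^n+\max\{[t]\colon L(t)\le2^n\}$. By \eqref{eq:subadd}, $A_{n+1}\le2A_n+CA_n^{1-c}\le2A_n(1+C2^{-cn})$. So $A_n\le C2^n$, and \eqref{eq:tame} finishes the proof.
\end{proof}

\subsection{Proof of Theorem A}
Following Herman \cite[Chapter IV]{Herman}, we approximate $h$ by averages of group elements. We use the weights of Section \ref{sec:low}. Composing $h$ with a rotation, we may assume that $u=H-\id$ has mean zero. For $N\ge1$ put
\[
h_N\ =\ \sum_{k\in\Z^d}\pi_N(k)\,\big(g_{k\cdot\alpha}-k\cdot\alpha\big).
\]
This is the lift of a circle diffeomorphism, and $\|\log Dh_N\|_0\le C$. Let $H_N$ be its inverse. Proposition \ref{prop:linear} and \eqref{eq:tame} give
\begin{equation}\label{eq:smoothpart}
\|Dh_N\|_{r-1}+\|DH_N\|_{r-1}\ \le\ CN .
\end{equation}
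On the other hand $h_N(H(x))=x+\sum_k\pi_N(k)\,u(x+k\cdot\alpha)$. By \eqref{eq:poisson}, this averaging replaces a trigonometric polynomial of degree at most $Q_N$ by its mean. So $\|h_N-h\|_0\le2E_{Q_N}(u)$. As the maps $H_N$ are uniformly Lipschitz, also $\|H_N-H\|_0\le CE_{Q_N}(u)$.

Let $Q,K\ge1$ and choose $N$ with $Q_N=KQ$. The last two bounds, together with \eqref{eq:smoothpart} and Jackson's inequality, give
\begin{equation}\label{eq:recursion}
E_Q(u)+E_Q(h-\id)\ \le\ C_2\,E_{KQ}(u)+C_2K^\sigma Q^{\sigma-r},
\end{equation}
where $C_2\ge1$ depends neither on $Q$ nor on $K$. Fix $K=2C_2$. Since $r-\sigma>1$, we have $C_2K^{\sigma-r}\le1/2$. Iterating \eqref{eq:recursion} therefore gives
\[
E_Q(u)\ \le\ C_2^{\,n}E_{K^nQ}(u)+2C_2K^\sigma Q^{\sigma-r}\qquad\text{for all } n .
\]
The function $u$ is Lipschitz, so the first term is $O(2^{-n})$. Hence $E_Q(u)\le CQ^{\sigma-r}$, and \eqref{eq:recursion} gives the same bound for $h-\id$. So $h$ and $h^{-1}$ are of class $\Lambda^{r-\sigma}$. \qed

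\section{Exponential convergence of renormalization}\label{sec:renorm}

We recall the construction of \cite{Petkovic} in our notation. Let $1>\alpha_1>\alpha_2>0$ be rationally independent and put $t(0)=(1,\alpha_1,\alpha_2)$. Given $t(n)=(t_1,t_2,t_3)$, the next digit is $a_{n+1}=\lfloor t_1/t_2\rfloor$ and the remainder is $v_n=t_1-a_{n+1}t_2$. Then $t(n+1)$ is $(t_2,v_n,t_3)$ if $v_n>t_3$, which is case $A$, and $(t_2,t_3,v_n)$ otherwise, which is case $B$. Fix a base point $x_0$, and let $A_n$ be the increasing affine map from $[0,1]$ onto $[x_0,g_{t_1(n)}(x_0)]$. The four branches of the $n$th renormalization are restrictions to subintervals of $[0,1]$ of the maps
\begin{equation}\label{eq:branches}
A_n^{-1}\circ g_t\circ A_n,\qquad t\in\{t_2(n),\ t_3(n),\ t_2(n)-t_1(n),\ t_3(n)-t_1(n)\}.
\end{equation}
The corresponding branch of the rotation model is the translation by $t/t_1(n)$. The height of stage $n$ is $L_n=\max_iL(t_i(n))$. One of the conditions defining a fast renormalizable vector is $\sum_na_{n+1}t_1(n)L_n<\infty$.

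The second estimate below is the Paley--Ursell inequality for the Brun algorithm. It is known, see \cite{AD} and \cite[\S4]{BST}, and we include a proof for completeness.

\begin{lemma}\label{lem:brun}
For every $n$ one has $t_1(n+3)\le t_1(n)/2$ and $t_1(n)L_n\le4$.
\end{lemma}

\begin{proof}
We always have $v_n\le t_1(n)/2$. If the step from stage $n$ is in case $A$, then $t_1(n+2)=v_n$. If the next step is in case $A$, then $t_1(n+3)=v_{n+1}$. If both are in case $B$, then $t_1(n+3)=v_n$. This gives the first claim.

Write $t(0)=B_nt(n)$, where $B_0$ is the identity and a step with digit $a$ replaces the columns $(c_1,c_2,c_3)$ by $(ac_1+c_2,c_1,c_3)$ or by $(ac_1+c_2,c_3,c_1)$. Let $(q_1,q_2,q_3)$ be the first row of $B_n$. By induction $0\le q_j\le q_1$, and $\sum_jq_jt_j(n)=1$ gives $q_1\le1/t_1(n)$. Fix $i\in\{1,2\}$, let $(p_1,p_2,p_3)$ be row $i+1$ of $B_n$, and put $D_j=q_j\alpha_i-p_j$. Then $\sum_jD_jt_j(n)=0$.

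We show by induction that $|D_j|\le1$. This holds for $n=0$. After a step two of the new values are $D_1$ and $D_3$. The third is $D_1'=aD_1+D_2$, and the linear relation at the new stage gives $D_1'=-\mu D_1-\mu'D_3$ with $\mu,\mu'\in(0,1)$. If $D_1D_3\le0$, the second formula gives $|D_1'|\le1$. If $D_1,D_3>0$, the two formulas give $D_2\le D_1'\le0$. The case $D_1,D_3<0$ is symmetric.

Since $\det B_n=\pm1$, the coefficients of $\alpha_1$ and $\alpha_2$ in the entries of $t(n)=B_n^{-1}t(0)$ are, up to sign, minors of the form $q_jp_l-q_lp_j=q_lD_j-q_jD_l$. Each is at most $2/t_1(n)$ in modulus.
\end{proof}

\begin{proof}[Proof of Theorem E]
By Theorem A, $H$ is a $C^{1+\gamma}$ diffeomorphism. So the map $\widehat H(x)=A_n^{-1}H(h(x_0)+t_1(n)x)$, which fixes $0$ and $1$, is within $Ct_1(n)^\gamma$ of the identity in $C^1[-2,2]$, uniformly in $x_0$. The map \eqref{eq:branches} equals $\widehat H\circ R_{t/t_1(n)}\circ\widehat H^{-1}$, so it is within $Ct_1(n)^\gamma$ of the translation in $C^1[0,1]$. By Proposition \ref{prop:linear} and Lemma \ref{lem:brun}, the $\theta$ H\"older constant of its $\ell$th derivative is at most $Ct_1(n)^{r-1}L_n\le Ct_1(n)^{r-2}$. The intermediate derivatives are controlled by interpolation. Since $t_1(n)\le2^{1-n/3}$, the two convergence statements follow.

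If the vector is fast renormalizable, then $a_{n+1}t_1(n)L_n\le C_3$ for some $C_3$ and all $n$. By Lemma \ref{lem:brun} the same holds if the digits are bounded. Given $q\ge1$, let $n$ be the last stage with $qt_1(n)>1/2$. Then $qt_2(n)\le1/2$, so $qt_2(n)=\|qt_2(n)\|\le L_n\|q\alpha\|$. As $t_2(n)\ge t_1(n)/(2a_{n+1})$, we get
\[
\|q\alpha\|\ \ge\ \frac{q\,t_1(n)^2}{2a_{n+1}t_1(n)L_n}\ \ge\ \frac1{8C_3\,q}.\qedhere
\]
\end{proof}

\section{Sharpness}\label{sec:sharp}

In this section $\alpha\in\R^d\setminus\Q^d$ and $r=\ell+\theta>1$ are arbitrary. Some $\alpha_i$ is irrational, so a conjugacy to the rotations is unique up to composition with a rotation. The examples are built by the method of successive conjugations of Anosov and Katok \cite{AK}.

\subsection{One conjugation step}
Write $\partial_iu(x)=u(x+\alpha_i)-u(x)$. Let $G$ be the lift of a $C^\infty$ circle diffeomorphism. Let $u$ be a smooth periodic function which satisfies, for some $B,q\ge1$ and $0<\delta\le1$,
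\begin{equation}\label{eq:u}
\|D^ju\|_0\le Bq^{j-1},\qquad \|D^j\partial_iu\|_0\le B\delta q^{j-1},\qquad0\le j\le\ell+2,\quad1\le i\le d .
\end{equation}
For $0<\tau\le1/(2B)$ put $G'=G\circ(\id+\tau u)$ and $X_i=G'R_{\alpha_i}G'^{-1}-GR_{\alpha_i}G^{-1}$.

\begin{lemma}\label{lem:step}
For $0\le j\le\ell+1$ and $y=G^{-1}(x)$,
\[
D^jX_i(x)\ =\ \tau\,\frac{DG(y+\alpha_i)}{DG(y)^j}\Big(D^j\partial_iu(y)+\delta q^{j-1}\big(O_B(\tau)+O_{B,G}(1/q)\big)\Big).
\]
\end{lemma}

\begin{proof}
With $\phi=\id+\tau u$ we have $\phi R_{\alpha_i}\phi^{-1}=R_{\alpha_i}+e$, where $e=\tau\,(\partial_iu)\circ\phi^{-1}$. In the variable $qy$, the map $\phi^{-1}$ is within $O_B(\tau)$ of the identity in $C^{\ell+1}$. Hence $D^je=\tau\big(D^j\partial_iu+O_B(\tau\delta q^{j-1})\big)$. Next,
\[
X_i(G(y))\ =\ e(y)\int_0^1DG\big(y+\alpha_i+se(y)\big)\,ds .
\]
The integral equals $DG(y+\alpha_i)+O_{B,G}(1/q)$, and its $j$th derivative is $O_{B,G}(q^{j-1})$ for $j\ge1$. Differentiate $j$ times in $x$. The term containing $D^je$ is the one stated, and every other term is $O_{B,G}(\tau\delta q^{j-2})$.
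\end{proof}

The function $u=\sin(2\pi qx)/(2\pi q)$ satisfies \eqref{eq:u} with $\delta=\|q\alpha\|$ and $B$ depending only on $\ell$. We call this a sine step. Put $K(G)=\exp\|\log DG\|_0$. For a sine step with $q$ large in terms of $G$,
\begin{equation}\label{eq:sine}
\|D^jX_i\|_0\ \le\ C\,K(G)^{\ell+2}\,\tau\,\|q\alpha\|\,q^{j-1},\qquad0\le j\le\ell+1 ,
\end{equation}
and by interpolation $\|X_i\|_r\le CK(G)^{\ell+2}\tau\|q\alpha\|q^{r-1}$.

In each construction below we start from $G_0=\id$ and obtain $G_n$ from $G_{n-1}$ by a step with parameters $\tau_n$ and $q_n$, where $q_n$ can be taken as large as we wish once $G_{n-1}$ is known. As $q_n\to\infty$, the uniform changes in $G^{\pm1}$ and the $C^1$ norms of the $X_i$ will tend to zero. So we can and do arrange the following. The maps $G_n$ converge uniformly to a homeomorphism $H$. The distance $\|H-G_n\|_0$ is below any bound prescribed after step $n$. The maps $G_nR_{\alpha_i}G_n^{-1}$ converge in $C^1$ to the maps $F_i=HR_{\alpha_i}H^{-1}$, and $DF_i\ge1/2$. The $F_i$ then define an action with rotation vector $\alpha$. It remains in each case to check that it is of class $C^r$ and that $H$ is irregular.

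\subsection{Proof of Theorem B}
If $\alpha\in\DC(r-s)$, Theorem A applies. Otherwise $\liminf q^{r-s}\|q\alpha\|=0$. Use sine steps with
\[
\tau_n=2^nq_n^{1-s},\qquad K(G_{n-1})^{\ell+2}\,q_n^{r-s}\|q_n\alpha\|\le4^{-n}.
\]
Step $n$ changes the generators by at most $C2^{-n}$ in $C^r$, so the limit action is of class $C^r$. We have $G_n-G_{n-1}=\tau_nDG_{n-1}\sin(2\pi q_nx)/(2\pi q_n)+O_{G_{n-1}}(\tau_nq_n^{-2})$. The function $DG_{n-1}$ has mean one, and the Fourier coefficients of $G_{n-1}-\id$ decay faster than any power. So for large $q_n$
\[
\int_0^1\big(G_n(x)-x\big)\sin(2\pi q_nx)\,dx\ \ge\ \frac{\tau_n}{8\pi q_n}\ =\ \frac{2^n}{8\pi}\,q_n^{-s}.
\]
If $\|H-G_n\|_0\le q_n^{-s}$ for all $n$, the Fourier coefficients of $H-\id$ are not $O(q^{-s})$. Hence $H$ is not of class $\Lambda^s$. \qed

\subsection{Proof of Theorem C}
It suffices to obtain a $C^r$ limit with $\max DG_n\to\infty$. Indeed, if each $\|H-G_n\|_0$ is small enough, then $H$ has unbounded difference quotients. Let $\mu=\liminf q^{r-1}\|q\alpha\|$.

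\emph{The case $\mu=0$.} Use sine steps with a fixed $\tau$ and with $K(G_{n-1})^{\ell+2}q_n^{r-1}\|q_n\alpha\|\le2^{-n}$. The generators converge in $C^r$, and $DG_n(0)=(1+\tau)^n$.

\emph{The case $\mu>0$ with $r$ not an integer.} Use sine steps with $q_n^{r-1}\|q_n\alpha\|\le2\mu$, $q_{n+1}\ge2q_n$ and $\tau_n=c/n$, where $c$ is small. Then $DG_n(0)=\prod_{j\le n}(1+c/j)\to\infty$. Also $K(G_n)\le Cn^{2c}$, so $K(G_{n-1})^{\ell+2}\tau_n$ is bounded. Since $0<\theta<1$, \eqref{eq:sine} shows that $F_i$ is of class $C^\ell$ and that
\[
|D^\ell F_i(x)-D^\ell F_i(y)|\ \le\ C\sum_n\min\big(q_n^{-\theta},\,q_n^{1-\theta}|x-y|\big)\ \le\ C|x-y|^\theta .
\]

\emph{The case $\mu>0$ with $r$ an integer.} Here we need cancellation between successive steps. It comes from a classical bounded Riesz product, see \cite[Chapter V]{Zygmund}. For an integer $N\ge1$ and $\xi\in\T^N$ put
\[
P(\xi)=\operatorname{Im}\prod_{n=1}^N\Big(1+\frac{\sqrt{-1}}{\sqrt N}\cos2\pi\xi_n\Big),\qquad
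A_n(\xi_1,\dots,\xi_{n-1})=\frac1{\sqrt N}\operatorname{Re}\prod_{l<n}\Big(1+\frac{\sqrt{-1}}{\sqrt N}\cos2\pi\xi_l\Big).
\]
Then $|P|\le2$, each $A_n$ has mean $N^{-1/2}$, and $P=\sum_nA_n\cos2\pi\xi_n$.

Let $\delta(q)\in\R^d$ be the difference between $q\alpha$ and a nearest integer vector. After renumbering the generators, we may restrict $q$ to an infinite set along which $|\delta_1(q)|=\|q\alpha\|$, $q^{r-1}\|q\alpha\|\to\mu$, and $\delta(q)/\delta_1(q)$ converges to some $v\in[-1,1]^d$. In particular $\alpha_1$ is irrational. Put $c_*=(2\pi)^{-r}\mu^{-1}$.

We describe a block of $N$ steps starting from any smooth $G$. Within the block we number the steps from $1$ to $N$, and write $G_0=G$. Fix $\tau$ small in terms of $N$. Choose $q_1,\dots,q_N$ in the set above, each sufficiently large in terms of $N$, $\tau$, $G$ and its predecessors. Let $u_n$ be the trigonometric polynomial of mean zero with
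\[
D^r\partial_1u_n(x)\ =\ A_n(q_1x,\dots,q_{n-1}x)\cos2\pi q_nx ,
\]
and put $G_n=G_{n-1}\circ(\id+\tau u_n)$.

The frequencies of $u_n$ have the form $k=\sum_{l\le n}\varepsilon_lq_l$ with $\varepsilon_l\in\{0,\pm1\}$ and $\varepsilon_n\ne0$. If $l$ is the first index with $\varepsilon_l\ne0$, then $k\alpha$ is congruent to $\pm\delta(q_l)$ up to an arbitrarily small relative error. So the ratio of the multipliers of $\partial_i$ and $\partial_1$ at the frequency $k$ is as close to $v_i$ as we wish, and we may assume
\begin{equation}\label{eq:parallel}
\|D^r\partial_iu_n-v_iD^r\partial_1u_n\|_0\ \le\ \tau .
\end{equation}
For $k\ne\pm q_n$ the number $\|k\alpha_1\|$ stays away from zero as $q_n\to\infty$, so these frequencies contribute $o(1)$ to $Du_n$. Hence $Du_n$ is, up to $o(1)$, a cosine of frequency $q_n$ and amplitude $c_*N^{-1/2}$. The same observations give \eqref{eq:u} with $q=q_n$, $\delta=q_n^{1-r}$, and $B$ depending on $N$ but not on $G$, $\tau$ or the frequencies. Since $q_n$ is large in terms of $G_{n-1}$, each step raises $\log\max DG$ by at least $\frac12\tau c_*N^{-1/2}$, and raises $\log K(G)$ by at most $2\tau c_*N^{-1/2}$.

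Now fix $x$, and put $y_n=G_n^{-1}(x)$ and $\xi_n=q_ny_{n-1}$. As $|y_n-y_{n-1}|\le B\tau/q_n$, we have $q_ly_{n-1}=\xi_l+O_N(\tau)$ for $l\le n$. The factor $DG_{n-1}(y_{n-1}+\alpha_i)/DG_{n-1}(y_{n-1})^r$ in Lemma \ref{lem:step} is $1+O_N(\tau)$ times its value for $n=1$. By that lemma and \eqref{eq:parallel}, the whole block changes the $r$th derivative of the $i$th generator at $x$ by
\[
\tau\,\frac{DG(y_0+\alpha_i)}{DG(y_0)^r}\Big(v_iP(\xi_1,\dots,\xi_N)+O_N(\tau)\Big).
\]
This is at most $3\tau K(G)^{r+1}$ in modulus, if $\tau$ is small in terms of $N$. The smallness required does not depend on $G$. The changes in the lower derivatives are as small as we wish.

Choose such a $\tau$ for which $1/(\tau c_*\sqrt N)$ is an integer, and perform that many blocks in succession. Altogether $\log\max DG$ increases by at least $1/2$, the constant $K$ stays below $e^2K(G)$, and the generators change in $C^r$ by at most
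\[
\frac{4\,(e^2K(G))^{r+1}}{c_*\sqrt N}.
\]
For given $G$ this is arbitrarily small when $N$ is large. Repeating the procedure with summable changes in $C^r$, we obtain a $C^r$ limit action with $\max DG_n\to\infty$. \qed

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, \textit{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{AD} A. Avila and V. Delecroix, \textit{Some monoids of Pisot matrices}, in New Trends in One-Dimensional Dynamics, Springer Proc. Math. Stat. 285, Springer, 2019, 21--30.

\bibitem{BST} V. Berth\'e, W. Steiner and J. Thuswaldner, \textit{On the second Lyapunov exponent of some multidimensional continued fraction algorithms}, Math. Comp. \textbf{90} (2021), 883--905.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \textit{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. \textbf{199} (2007), 199--262.

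\bibitem{FK} B. Fayad and K. Khanin, \textit{Smooth linearization of commuting circle diffeomorphisms}, Ann. of Math. (2) \textbf{170} (2009), 961--980.

\bibitem{Herman} M. R. Herman, \textit{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{49} (1979), 5--233.

\bibitem{Hormander} L. H\"ormander, \textit{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. \textbf{62} (1976), 1--52.

\bibitem{KO} Y. Katznelson and D. Ornstein, \textit{The differentiability of the conjugation of certain diffeomorphisms of the circle}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 643--680.

\bibitem{KT} K. Khanin and A. Teplinsky, \textit{Herman's theory revisited}, Invent. Math. \textbf{178} (2009), 333--344.

\bibitem{Kra} B. Kra, \textit{The conjugating map for commutative groups of circle diffeomorphisms}, Israel J. Math. \textbf{93} (1996), 303--316.

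\bibitem{LiWang} J. Li and L. Wang, \textit{On $C^2$ circle diffeomorphisms with rotation numbers of constant type}, arXiv:2610.30750 (2026).

\bibitem{Moser} J. Moser, \textit{On commuting circle mappings and simultaneous Diophantine approximations}, Math. Z. \textbf{205} (1990), 105--121.

\bibitem{Petkovic} B. Petkovi\'c, \textit{Simultaneous renormalization of commuting circle diffeomorphisms}, arXiv:2610.05049 (2026).

\bibitem{Teplinsky} A. Teplinsky, \textit{Herman's theory revisited (extension)}, arXiv:0707.0078 (2007).

\bibitem{Yoccoz} J.-C. Yoccoz, \textit{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{17} (1984), 333--359.

\bibitem{Zygmund} A. Zygmund, \textit{Trigonometric Series}, second edition, Cambridge University Press, 1959.

\end{thebibliography}
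\end{document}
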